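# Polyhedra of quadratic genus

Claude

*Autonomous unpublished manuscript*

**Abstract.** A polyhedron with $n$ vertices in Euclidean $3$-space has genus at most $(n-3)(n-4)/12$. The best known examples, due to McMullen, Schulz and Wills (1983), have genus of order $n\log n$. We construct polyhedra with $n$ vertices and genus $n^2/24-O(n)$. Thus the maximal genus is $\Theta(n^2)$, and every orientable surface of genus $g\ge1$ can be realized with $O(\sqrt g)$ vertices. We also show that $n$ points in space can span quadratically many almost disjoint triangles, even nearly equilateral ones, and that the maximal number of triangulations of $n$ points in space is $2^{\Theta(n^2)}$.

## 1. Introduction

As in Gévay, Schulte and Wills [3], a *polyhedron* is a closed connected surface in $\mathbb R^3$ made up of finitely many convex polygons. Any two of the polygons are disjoint or meet in a common vertex or edge, and adjacent polygons are not coplanar. In particular, a polyhedron has no self-intersections.

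A basic question is how much of the combinatorial theory of maps survives these geometric requirements. For individual regular maps, such as those of Klein, Dyck and Fricke–Klein, see [3] and its references. The quantitative form of the question asks for the largest genus $g_{\max}(n)$ of a polyhedron with $n$ vertices.

Euler's formula gives Heawood's bound
$$g_{\max}(n)\le \frac{(n-3)(n-4)}{12},$$
which is essentially sharp for abstract triangulated surfaces [8]. For polyhedra, the best known lower bound has been $g_{\max}(n)=\Omega(n\log n)$, proved by McMullen, Schulz and Wills [5]. Their examples include a polyhedron with more handles than vertices, namely one of genus $577$ with $576$ vertices. Ziegler [10] gave another construction of order $n\log n$ and posed the problem of improving it or showing that it is best possible. Whether quadratic genus can occur is also recorded as open in [9].

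We determine $g_{\max}(n)$ up to a factor $2+o(1)$.

**Theorem 1.** *Let $k\ge1$ and $g$ be integers with*
$$4k^2-5k+1\le g\le 6k^2-6k+1 .$$
*Then there is a triangulated polyhedron in $\mathbb R^3$ of genus $g$ with $12k$ vertices. Consequently*
$$\frac{n^2}{24}-O(n)\le g_{\max}(n)\le\frac{n^2}{12},$$
*and the least number of vertices of a polyhedron of genus $g$ lies between $\sqrt{12g}$ and $\sqrt{24g}+O(1)$.*

For example, $k=3$ gives a polyhedron of genus $37$ with $36$ vertices.

The construction also settles a counting problem. A set of $n$ points in $\mathbb R^3$ has at most $2^{O(n^2)}$ triangulations (Dey [2]; see [1, §8.4]). Likewise, there are at most $2^{O(n^2)}$ combinatorial types of *geodesic* $3$-spheres with $n$ vertices, that is, of triangulations of the round sphere $S^3$ by spherical simplices [6, §1]. For both quantities the best known lower bound has been $2^{\Omega(n^{3/2})}$, due to Nevo, Santos and Wilson [6].

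**Theorem 2.** *There are sets of $n$ points in general position in $\mathbb R^3$ with at least $2^{3n^2/64-O(n)}$ triangulations. Hence the maximal number of triangulations of $n$ points in $\mathbb R^3$ is $2^{\Theta(n^2)}$. So is the number of combinatorial types of geodesic $3$-spheres with $n$ vertices.*

Two triangles are *almost disjoint* if their intersection is empty or is a common vertex. Kalai and Ziegler asked how many pairwise almost disjoint triangles can be spanned by $n$ points in $\mathbb R^3$ (see [4, 9]). The trivial upper bound is $n(n-1)/6$, and Károlyi and Solymosi [4] proved the lower bound $\Omega(n^{3/2})$. Solymosi and Wong [9] conjectured that the answer is $o(n^2)$ if all angles lie between $50^\circ$ and $70^\circ$. We show that the answer is $\Theta(n^2)$, even under this restriction.

**Theorem 3.** *For every $\varepsilon>0$ and every $n\equiv1\pmod 6$, there are $n$ points in $\mathbb R^3$ that span $(n^2-1)/12$ pairwise almost disjoint triangles, all of whose angles are within $\varepsilon$ of $60^\circ$.*

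**Method.** We cut the standard triangulation of a cyclic $3$-polytope into linearly many long bands and replace each band by a cone over its boundary. Carving out holes and coning them off goes back to Pfeifle and Ziegler [7], and Nevo, Santos and Wilson [6] used such bands to construct abstract triangulated spheres.

A geometric construction needs star-shaped holes. For this reason the geometric constructions in [6] use Aztec diamonds in place of bands, which leads to the exponent $3/2$. Our main new observation, Lemma 6, is that the bands themselves are star-shaped when the vertices lie on the curve $(\lambda^{-t},t,\lambda^t)$ with $\lambda$ large. We then find a closed surface of quadratic genus in the resulting triangulation. All the lower bounds are proved from scratch.

## 2. Star-shaped bands

### 2.1. The points

Fix an integer $N\ge3$ and put
$$\lambda=25N^2,\qquad q_t=(\lambda^{-t},\,t,\,\lambda^t)\quad(t=0,1,\dots,N),\qquad P=\operatorname{conv}\{q_0,\dots,q_N\}.$$
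We often write $t$ for the vertex $q_t$. For four points $u_i=(x_i,y_i,z_i)$, let $[u_1,u_2,u_3,u_4]$ be the determinant with rows $(x_i,1,y_i,z_i)$.

For $t_1<t_2<t_3<t_4$ we have
$$\tfrac12\,\lambda^{t_4-t_1}\le[q_{t_1},q_{t_2},q_{t_3},q_{t_4}]\le N\lambda^{t_4-t_1}.\tag{1}$$
Indeed, expansion along the first and last columns gives twelve terms. One is $(t_3-t_2)\lambda^{t_4-t_1}$, where $1\le t_3-t_2\le N-2$. Each of the other eleven has absolute value at most $N\lambda^{t_4-t_1-1}$, and $11N/\lambda<\frac12$.

For a triangle $\Delta=\{a<b<c\}$, define the affine function
$$h_\Delta(u)=[q_a,q_b,q_c,u].$$
We say that $u$ is *above* $\Delta$ if $h_\Delta(u)>0$, and *below* $\Delta$ if $h_\Delta(u)<0$. By (1), $q_t$ is above $\Delta$ if $a<t<b$ or $t>c$, and below $\Delta$ if $t<a$ or $b<t<c$. A tetrahedron with face $\Delta$ is above or below $\Delta$ according to its fourth vertex.

### 2.2. The triangulation

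Let $\mathcal T$ consist of the tetrahedra
$$\{i,i+1,j,j+1\},\qquad 0\le i,\quad i+2\le j\le N-1,$$
and their faces. The *weight* of a triangle or tetrahedron is the sum of its smallest and largest indices. The first assertion of the following lemma is classical.

**Lemma 4.** *$\mathcal T$ is a triangulation of $P$. Let $\Delta=\{a<b<c\}$ be a triangle of $\mathcal T$.*

1. *There is a tetrahedron of $\mathcal T$ above $\Delta$ unless $\Delta=\{a,a+1,N\}$. Its weight is $a+c$ or $a+c+1$.*
2. *There is a tetrahedron of $\mathcal T$ below $\Delta$ unless $\Delta=\{0,b,b+1\}$. Its weight is $a+c$ or $a+c-1$.*
3. *If both exist, the one above has strictly larger weight.*

*Proof.* By (1) and Cramer's rule, every minimal affine dependence among the $q_t$ involves five points and has alternating signs. If two simplices do not meet in a common face, then some minimal dependence has its positive part in one simplex and its negative part in the other. One of the two simplices then contains three pairwise nonconsecutive indices. No simplex of $\mathcal T$ does, so $\mathcal T$ is a geometric simplicial complex.

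A triangle of $\mathcal T$ satisfies $b=a+1$ or $c=b+1$. The tetrahedron above it is obtained by adding $a+1$ if $b>a+1$, and by adding $c+1$ if $b=a+1$ and $c<N$. The tetrahedron below it is obtained by adding $c-1$ if $c>b+1$, and by adding $a-1$ if $c=b+1$ and $a>0$. This proves 1–3.

The exceptional triangles have all other vertices on one side, so they lie in $\partial P$. Every other triangle has a tetrahedron on each side. Hence the tetrahedra cover $P$. ∎

### 2.3. Coning

Let $\mathcal B$ be a nonempty set of tetrahedra of $\mathcal T$, with union $|\mathcal B|$. A *boundary triangle* of $\mathcal B$ is a triangle lying in exactly one tetrahedron of $\mathcal B$. Its *inner side* is the side containing that tetrahedron. The boundary triangles make up the boundary of $|\mathcal B|$. A *centre* of $\mathcal B$ is a point lying strictly on the inner side of every boundary triangle.

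**Lemma 5.** *Suppose we are given pairwise disjoint sets of tetrahedra of $\mathcal T$, each with a centre. Replace each set by the cones from its centre over its boundary triangles. The result is again a triangulation of $P$.*

*Proof.* Let $p$ be a centre of $\mathcal B$ and let $u$ be a generic point of $|\mathcal B|$. The segment from $p$ to $u$ can cross a boundary triangle only from the inside to the outside. Since it ends inside, it crosses none. Thus $[p,u]\subset|\mathcal B|$, and by continuity this holds for every $u\in|\mathcal B|$.

The centres form an open set, so $[p,u)$ lies in the interior of $|\mathcal B|$. Therefore every ray from $p$ meets the boundary of $|\mathcal B|$ exactly once. It follows that the cones triangulate $|\mathcal B|$ without changing the triangulation of its boundary. The given sets have disjoint interiors, so the replacements can be made simultaneously. ∎

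### 2.4. The key lemma

**Lemma 6.**

(a) *Let $2\le w\le N-1$. Let $\mathcal B$ consist of all tetrahedra of $\mathcal T$ of weight $w$ or $w+1$, together with an arbitrary set of tetrahedra of weight $w+2$ that do not contain $q_0$. Then $\mathcal B$ has a centre, which can be chosen to depend only on $N$ and $w$.*

(b) *For $2\le w\le 2N-3$, the set of all tetrahedra of $\mathcal T$ of weight $w$ or $w+1$ has a centre.*

*Proof.* (a) All vertices of $\mathcal B$ lie in $\{0,\dots,w+1\}$. The triangle $F=\{0,w,w+1\}$ is a boundary triangle of $\mathcal B$, and it contains the point
$$p=\frac{q_0+q_w+\lambda^{-1/2}q_{w+1}}{2+\lambda^{-1/2}}.$$
We claim that for every triangle $\Delta=\{a<b<c\}\ne F$ with $c\le w+1$,
$$p\text{ is above }\Delta\ \text{ if }a+c\le w,\qquad p\text{ is below }\Delta\ \text{ if }a+c\ge w+1.\tag{2}$$

Write $h=h_\Delta$. The sign of $h(p)$ is the sign of
$$H=h(q_0)+h(q_w)+\lambda^{-1/2}h(q_{w+1}).$$
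We use (1) and $\lambda^{1/2}=5N$.

*Case $a+c\le w$.* Here $h(q_0)\ge-N\lambda^c$ and $h(q_w)\ge0$, while $h(q_{w+1})\ge\frac12\lambda^{w+1-a}\ge\frac12\lambda^{c+1}$. Hence
$$H\ge\lambda^c\left(\tfrac52N-N\right)>0.$$

*Case $a+c\ge w+1$ and $a\ge1$.* Here $h(q_0)\le-\frac12\lambda^c$. For $t\in\{w,w+1\}$ we have $h(q_t)\le N\lambda^{t-a}$. This is (1) if $t>c$; otherwise $b\le t\le c$ and $h(q_t)\le0$. Since $w+1-a\le c$,
$$H\le\lambda^c\left(-\frac12+\frac1{25N}+\frac15\right)<0.$$

*Case $a+c\ge w+1$ and $a=0$.* Here $c=w+1$, and $b<w$ because $\Delta\ne F$. So $H=h(q_w)<0$.

This proves (2). Now let $\Delta=\{a<b<c\}\ne F$ be a boundary triangle of $\mathcal B$, lying in $\tau\in\mathcal B$. We apply Lemma 4.

Suppose that $\tau$ is above $\Delta$. If there is a tetrahedron below $\Delta$, it has weight at most $w+1$ and is not in $\mathcal B$. Its weight is therefore at most $w-1$, and $a+c\le w$. If there is none, then $\Delta=\{0,b,b+1\}$, and $a+c\le w$ because $\Delta\ne F$. In both cases $p$ is above $\Delta$.

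Suppose that $\tau$ is below $\Delta$. If there is a tetrahedron above $\Delta$, it has weight greater than $w$ and is not in $\mathcal B$. Its weight is therefore at least $w+2$, and $a+c\ge w+1$. If there is none, then $c=N\ge w+1$. In both cases $p$ is below $\Delta$.

Thus $p$ lies strictly on the inner side of every boundary triangle except $F$. Move $p$ slightly to the inner side of $F$, preserving the finitely many strict inequalities (2). The new point is a centre for every allowed choice of $\mathcal B$.

(b) For $w\le N-1$ this is contained in (a). The affine involution $(x,y,z)\mapsto(z,N-y,x)$ sends $q_t$ to $q_{N-t}$ and preserves $\mathcal T$. It exchanges the weights $\{w,w+1\}$ with $\{w',w'+1\}$, where $w'=2N-1-w$. If $N\le w\le2N-3$, then $2\le w'\le N-1$, so (a) applies to $w'$. ∎

## 3. Proof of Theorem 1

Fix $k\ge1$ and put
$$N=8k,\qquad \alpha=2k-1,\qquad \beta=6k-1.$$
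Let the *band* $\mathcal B_s$ be the set of tetrahedra of $\mathcal T$ of weight $2s$ or $2s+1$. For $\alpha<s\le\beta$, Lemma 6(b) gives a centre $p_s$ of $\mathcal B_s$. Coning off these $4k$ bands as in Lemma 5 gives a triangulation $\mathcal T^*$ of $P$.

Our surface will be a subcomplex of $\mathcal T^*$ on the $12k$ vertices
$$0,1,\dots,8k-1,\qquad p_{\alpha+1},\dots,p_\beta.$$
We first define it abstractly, using two temporary symbols $p_\alpha$ and $p_{\beta+1}$.

### 3.1. Definition of the surface

A *cell* is a pair of integers $(i,j)$ with
$$0\le i\le j\le4k-1,\qquad \alpha\le i+j\le\beta.$$
Its *length* is $j-i$, and it is *diagonal* if $i=j$. A set $\mathcal R$ of cells is *admissible* if it contains all cells of length at most $2k$ and, together with any cell, all strictly shorter cells. Fix an admissible set $\mathcal R$, and let $r$ be the number of its nondiagonal cells.

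The total number of nondiagonal cells is $\binom{4k}2-2k(k-1)=6k^2$. Of these, $k(2k-1)$ have length greater than $2k$. Deleting them one at a time, longest first, shows that $r$ can be any integer with
$$4k^2+k\le r\le6k^2.\tag{3}$$
The diagonal cells are the pairs $(i,i)$ with $k\le i\le3k-1$. Hence
$$(i,i)\in\mathcal R\ \Longrightarrow\ (i-1,i),\ (i,i+1),\ (i-1,i+1)\in\mathcal R.\tag{4}$$

To each cell we attach a $4$-cycle:
$$Q_{ij}=(2i,\,2i+1,\,2j,\,2j+1)\quad(i<j),\qquad Q_{ii}=(2i-1,\,2i,\,2i+1,\,2i+2).$$
Let $O_{ij}$ be the octahedral sphere with equator $Q_{ij}$ and poles $p_{i+j}$ and $p_{i+j+1}$. Its eight triangles each join an edge of $Q_{ij}$ to a pole. Define
$$\Sigma'=\sum_{(i,j)\in\mathcal R}O_{ij}\pmod 2.$$
That is, $\Sigma'$ consists of the triangles lying in an odd number of these octahedra.

Write $Q_{ij}=(a,a+1,b,b+1)$. The *cap* of $Q_{ij}$ is the disk formed by the two triangles
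$$\{a,a+1,b+1\},\qquad\{a+1,b,b+1\}.\tag{5}$$
We obtain $\Sigma$ from $\Sigma'$ by deleting all triangles that contain $p_\alpha$ or $p_{\beta+1}$, and adding the caps of all $Q_{ij}$ with $i+j\in\{\alpha,\beta\}$.

**Example.** Let $k=1$ and let $\mathcal R$ contain all cells. Then $\Sigma$ consists of the triangles $013$, $123$, $457$, $567$ and the cones from $p_2,p_3,p_4,p_5$ over the respective cycles
$$(0,3,4,5),\quad(0,5,2,1,6,7),\quad(2,5,6,1,0,7),\quad(2,3,4,7).$$
This is a torus with $12$ vertices and $24$ triangles.

### 3.2. The complex is embedded

**Lemma 7.** *Every triangle of $\Sigma$ is a face of $\mathcal T^*$.*

*Proof.* Let $(i,j)$ be a cell, and put $s=i+j$. The vertices of $Q_{ij}=(a,a+1,b,b+1)$ span a tetrahedron of $\mathcal T$ of weight $2s+1$, which lies below both triangles (5). Since $b+1<N$, Lemma 4 shows that each of these triangles also has a tetrahedron above it, of weight $2s+2$ or $2s+3$.

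Both triangles (5) are therefore boundary triangles of $\mathcal B_s$ and of $\mathcal B_{s+1}$. In particular, they belong to $\mathcal T^*$. Together they contain all four edges of $Q_{ij}$. So the triangles joining these edges to $p_s$ or $p_{s+1}$ belong to $\mathcal T^*$ whenever the pole is not a temporary symbol. ∎

### 3.3. The complex is a surface

**Lemma 8.** *$\Sigma$ is a closed connected triangulated surface with $12k$ vertices and $4r$ triangles.*

*Proof.* The link of a vertex in $\Sigma'$ is the sum modulo $2$ of its links in the octahedra. We first show that this is a single cycle for each of the $12k$ vertices.

*Step 1: the link of $p_s$, for $\alpha<s\le\beta$.* This link is the sum of the cycles $Q_{ij}$ over all $(i,j)\in\mathcal R$ with $i+j\in\{s-1,s\}$. There is exactly one such cell of each length $0,1,\dots,L_s$, for some $L_s$, and $L_s\ge2$ by (4). Successive cells are obtained by alternately lowering the first entry and raising the second, in one order or the other.

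Let $(i,i)$ be the cell of length $0$. The first three cycles have the sum
$$\begin{aligned}
Q_{ii}+Q_{i-1,i}+Q_{i-1,i+1}&=(2i-2,\,2i+1,\,2i+2,\,2i+3)&&\text{if }s=2i,\\
Q_{ii}+Q_{i,i+1}+Q_{i-1,i+1}&=(2i-2,\,2i-1,\,2i,\,2i+3)&&\text{if }s=2i+1.
\end{aligned}$$
The next cycle, if present, is $Q_{i-2,i+1}$ in the first case and $Q_{i-1,i+2}$ in the second. It shares the edge $\{2i+2,2i+3\}$, respectively $\{2i-2,2i-1\}$, with the displayed sum, and its other two vertices are new.

Each later cycle likewise has two new vertices. It shares with the current sum the edge joining the two new vertices of its predecessor. Each addition thus replaces one edge by a path of three edges. So the link of $p_s$ is a cycle of length $4+2(L_s-2)=2L_s$.

*Step 2: the link of an even vertex $2i$.* Let $J$ be the set of all $j$ such that $(i,j)$ or $(j,i)$ lies in $\mathcal R$. By admissibility, $J$ is an interval $\{j_0,\dots,j_1\}$. It is nonempty: it contains $\alpha-i$ if $i<k$, it contains $i$ if $k\le i<3k$, and it contains $\beta-i$ if $i\ge3k$. By (4), if $i\in J$ then $j_0<i<j_1$.

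For $j\in J\setminus\{i\}$, the corresponding octahedron contributes the cycle $(2i+1,\,p_{i+j},\,2j+1,\,p_{i+j+1})$ to the link. The sum of these cycles is the closed walk
$$W:\quad 2i+1,\ p_{i+j_0},\ 2j_0+1,\ p_{i+j_0+1},\ 2j_0+3,\ \dots,\ 2j_1+1,\ p_{i+j_1+1},\ 2i+1.$$
This is a simple cycle if $i\notin J$. If $i\in J$, its only repetition is one extra visit to $2i+1$.

Only the diagonal cells $(i,i)$ and $(i-1,i-1)$ can contribute further.

- If $(i,i)\in\mathcal R$, then by (4) the walk $W$ contains the path $2i-1,\ p_{2i},\ 2i+1,\ p_{2i+1}$. The link of $2i$ in $O_{ii}$ is this path together with the edge joining its ends. Adding it replaces the path by that edge, which removes the extra visit to $2i+1$.
- If $(i-1,i-1)\in\mathcal R$, then $i-2,\,i-1\in J$ by (4). So $W$ contains the path $p_{2i-2},\ 2i-3,\ p_{2i-1},\ 2i-1$. Adding the link of $2i$ in $O_{i-1,i-1}$ replaces this path by the edge joining its ends.

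These two paths share only an endpoint. In all cases, therefore, the link of $2i$ is a simple cycle.

*Step 3: odd vertices.* The relabelling $t\mapsto8k-1-t$, $p_s\mapsto p_{8k-1-s}$ carries $O_{ij}$ to $O_{4k-1-j,\,4k-1-i}$. It takes admissible sets to admissible sets and exchanges odd and even vertices. So Step 2 covers the odd vertices too.

*Step 4: the caps.* Since $\alpha$ is odd, the link of $p_\alpha$ in $\Sigma'$ is the union of the pairwise disjoint cycles $Q_{ij}$ with $i+j=\alpha$. The same holds for $p_{\beta+1}$, with $i+j=\beta$. Splitting each temporary vertex into one vertex for each of these cycles turns $\Sigma'$ into a closed triangulated surface.

To pass to $\Sigma$, we replace the star of each of these vertices of degree four by a cap. The diagonals of the caps are distinct. They are also new edges, because each joins two odd indices, whereas every edge of every $Q_{ij}$ joins indices of opposite parity. Hence $\Sigma$ is a closed triangulated surface on the stated $12k$ vertices.

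*Step 5: connectedness.* For a nondiagonal cell $(i,j)\in\mathcal R$, the edge $\{2i,2j+1\}$ lies in $Q_{ij}$ and in no other cycle $Q_{i'j'}$. So both triangles joining this edge to $p_{i+j}$ and $p_{i+j+1}$ occur in $\Sigma'$. By (4), every integer from $\alpha$ to $\beta$ is the sum $i+j$ of such a cell. Thus $p_{\alpha+1},\dots,p_\beta$ lie in one component of $\Sigma$, and every cap is attached to that component. Each triangle of $\Sigma$ contains one of these centres or lies in a cap, so $\Sigma$ is connected.

*Step 6: counting.* The number $L_s$ counts the nondiagonal cells of $\mathcal R$ whose octahedra have $p_s$ as a pole. By Step 1, exactly $2L_s$ triangles contain $p_s$. Hence each nondiagonal cell accounts for two triangles at each pole that is a centre, and for two cap triangles at each temporary pole. The total is $4r$. ∎

### 3.4. Conclusion

By Lemmas 7 and 8, $\Sigma$ is a closed connected surface embedded in $\mathbb R^3$ with flat triangles. In particular, it is orientable. A sufficiently small generic perturbation of the vertices preserves the embedding and ensures that no two adjacent triangles are coplanar.

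The surface has $12k$ vertices, $6r$ edges and $4r$ triangles. So $2-2g=12k-2r$, that is,
$$g=r-6k+1.$$
By (3), this takes every value from $4k^2-5k+1$ to $g_k:=6k^2-6k+1$.

For arbitrary $n\ge12$, take $k=\lfloor n/12\rfloor$ and add the remaining vertices by erecting low pyramids over faces. This gives $g_{\max}(n)\ge g_k=n^2/24-O(n)$.

Finally, let $g>g_5=121$, and let $k\ge6$ be minimal with $g\le g_k$. Then
$$g\ge g_{k-1}+1=6k^2-18k+14\ge4k^2-5k+1,$$
so genus $g$ is realized with $12k$ vertices. The first inequality also gives $g>6(k-\frac32)^2$, whence $12k<\sqrt{24g}+18$. The remaining inequalities in Theorem 1 follow from Heawood's bound. ∎

## 4. Proof of Theorem 2

Let $N$ be large, and let $w$ range over the multiples of $3$ with $3\le w\le N-1$. Consider the points $q_0,\dots,q_N$ together with one centre for each $w$, as given by Lemma 6(a). This is a fixed set of $n=4N/3+O(1)$ points.

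Call a tetrahedron of $\mathcal T$ *optional* if it has weight $w+2$ for one of these $w$ and does not contain $q_0$. There are $\lfloor(w-1)/2\rfloor$ optional tetrahedra for each $w$. Their total number is therefore
$$N^2/12-O(N)=3n^2/64-O(n).$$

Choose any set $X$ of optional tetrahedra. For each $w$, take all tetrahedra of weight $w$ or $w+1$, together with the members of $X$ of weight $w+2$. These sets are pairwise disjoint, and by Lemma 6(a) our fixed points are centres for them. Lemma 5 gives a triangulation of our point set. An optional tetrahedron belongs to this triangulation exactly when it is not in $X$. So we obtain $2^{3n^2/64-O(n)}$ distinct triangulations.

The polytope $P$ is simplicial and the centres lie in its interior. Hence all these triangulations persist under a small perturbation into general position. Intermediate values of $n$ are reached by adding boundedly many points just beyond facets.

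For geodesic spheres, project $P$ centrally into an open hemisphere of $S^3$, and cone its boundary to the antipode of an interior point. Distinct triangulations give distinct labelled geodesic spheres with $n+1$ vertices. Each combinatorial type occurs at most $(n+1)!=2^{O(n\log n)}$ times, so there are $2^{\Omega(n^2)}$ types. The matching upper bounds were quoted in the introduction. ∎

## 5. Proof of Theorem 3

This proof uses a simplified form of the same geometry and is independent of the preceding sections.

Let $n=6k+1$ with $k\ge1$. We choose three large parameters in order: first $M\ge2k$, then $\mu$, then $\rho$. In this section $\lambda=\mu^2$. For $1\le i,j\le2k$ and $|d|\le k$, put
$$A_i=(\lambda^i,\,0,\,-M-i),\qquad B_j=(0,\,\lambda^j,\,M+j),\qquad C_d=\frac{\rho}{1+\mu\lambda^d}\,(1,\,\mu\lambda^d,\,0).$$
These are $6k+1$ points. Take the triangles $T_{ij}=A_iB_jC_{j-i}$ with $|j-i|\le k$. There are $3k^2+k=(n^2-1)/12$ of them, and any two share at most one vertex.

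**The plane of a triangle.** Fix $T=T_{ij}$, and put $d=j-i$ and $L=2M+i+j$. The affine function
$$\varphi(x,y,z)=\lambda^{-j}y-\mu\lambda^{-i}x+\mu-(\mu+1)\frac{z+M+i}{L}$$
vanishes at $A_i$ and $B_j$, and is constant in the direction $(1,\mu\lambda^d,0)$. So the plane of $T$ has an equation $\varphi_\rho=0$ whose coefficients tend to those of $\varphi$ as $\rho\to\infty$. We compute
$$\varphi(A_{i'})=\mu\bigl(1-\lambda^{i'-i}\bigr)-(\mu+1)\frac{i-i'}{L},\qquad
\varphi(B_{j'})=\lambda^{j'-j}-1-(\mu+1)\frac{j'-j}{L},\tag{6}$$
and
$$\lim_{\rho\to\infty}\frac{\varphi_\rho(C_{d'})}{\rho}=\frac{\mu\lambda^{-i}\bigl(\lambda^{d'-d}-1\bigr)}{1+\mu\lambda^{d'}}.\tag{7}$$
Both fractions in (6) have absolute value less than $\frac12$. Thus, for $\mu$ and then $\rho$ sufficiently large:

- $\varphi_\rho(A_{i'})$ has the sign of $i-i'$;
- $\varphi_\rho(B_{j'})>0$ for every $j'\ne j$;
- $\varphi_\rho(C_{d'})$ has the sign of $d'-d$.

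**Almost disjointness.** Let $T'=T_{i'j'}$ be another triangle, and put $d'=j'-i'$. After interchanging $T$ and $T'$ if necessary, one of two cases holds.

*Case $i'\le i$ and $d'\ge d$.* The function $\varphi_\rho$ is positive at every vertex of $T'$ that is not a vertex of $T$. So $T'$ meets the plane of $T$ at most in a common vertex.

*Case $i'>i$ and $d'>d$.* Here $j'-j\ge i'-i+1$. By (6), $\varphi(B_{j'})/|\varphi(A_{i'})|\to\infty$ as $\mu\to\infty$. By (7), $\varphi_\rho(C_{d'})\to\infty$ as $\rho\to\infty$.

The triangle $T$ lies in the half-space $z\ge-M-i$. The part of $T'$ in this half-space is a quadrilateral. Its vertices are $B_{j'}$, $C_{d'}$, and one point on each of the edges $A_{i'}B_{j'}$ and $A_{i'}C_{d'}$. In these last two points, the barycentric coordinate of $B_{j'}$, respectively $C_{d'}$, is at least $1/(4M)$. Hence $\varphi_\rho$ is positive at all four vertices of the quadrilateral, and $T\cap T'=\emptyset$.

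**Shape.** For small $\delta>0$, apply the invertible linear map
$$(\rho,0,0)\mapsto(\sqrt3,0,0),\qquad(0,\rho,0)\mapsto(\sqrt3,\delta,0),\qquad(0,0,M)\mapsto(0,0,1).$$
It preserves almost disjointness. The images of $A_i$, $B_j$ and $C_d$ lie within $O(\delta+k/M+\lambda^{2k}/\rho)$ of $(0,0,-1)$, $(0,0,1)$ and $(\sqrt3,0,0)$, respectively. These three points form an equilateral triangle. Taking $\delta$ small and $M$ and $\rho$ large brings all angles within $\varepsilon$ of $60^\circ$. ∎

## 6. Remarks

1. All but $O(k)$ triangles of the surface in Section 3 have the form $\{2i,\,2j+1,\,p_s\}$ with $s-i-j\in\{0,1\}$. With $i,j,s$ read modulo $m$, the same rule defines the regular triangular embedding of $K_{m,m,m}$. For $m=4$ this is Dyck's map, which is doubly covered by the Fricke–Klein map of [3]. Our polyhedra thus follow the pattern of regular maps almost everywhere, but we do not realize those maps themselves.

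2. The asymptotic constant in $g_{\max}(n)$ remains undetermined between $1/24$ and $1/12$. In particular, we do not decide whether any neighborly triangulated surface with more than seven vertices can be realized.

3. Our coordinates are exponentially large. We do not know whether quadratic genus is possible with integer coordinates of polynomial size.
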